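\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{question}{Question}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\XX}{\mathfrak{X}^0_\mu}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\SDiff}{SDiff}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\begin{document}

\title[Coadjoint invariants and a smooth closing lemma]{Invariants of coadjoint orbits and a smooth closing lemma for exact 3D flows}
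\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every closed three-manifold we construct a $C^1$-continuous invariant of exact volume-preserving vector fields that is non-constant on every $C^\infty$-open subset of every nonzero helicity level. Near non-vanishing fields we obtain infinitely many independent invariants of this kind. Coadjoint orbits of nonzero helicity are shown to be nowhere dense in their level in the $C^k$-topology for all $0\le k\le\infty$. This extends $C^1$ results of Cardona, Chaidez and Torres de Lizaur on a question of Arnold and Khesin. The main ingredient is a smooth closing lemma: a $C^\infty$-generic non-vanishing exact field of given nonzero helicity has equidistributed closed orbits. No contact or stability condition is needed, so the closing lemma also holds for compact regular energy levels in $\R^4$. At zero helicity our results are complete only in the $C^0$- and $C^1$-topologies.
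\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected three-manifold with a volume form $\mu$. We write $\XX(M)$ for the space of smooth vector fields $X$ that are \emph{exact}, meaning that $\iota_X\mu=d\alpha$ for some one-form $\alpha$. The group $\SDiff_\mu(M)$ of volume-preserving diffeomorphisms acts on this space. Following the usage in hydrodynamics, we call its orbits $\mathcal O(X)$ \emph{coadjoint orbits}, and we call a function constant on them an \emph{invariant}. The basic example is the helicity
\[
\cH(X)=\int_M\alpha\wedge d\alpha ,
\]
whose level sets we denote by $\XX(h)$.

Every sufficiently regular integral invariant is a function of helicity \cite{EPT,KPY}. Arnold and Khesin \cite[Section I.9]{AK} asked whether a coadjoint orbit can even be somewhere dense in its helicity level, in some topology. Cardona, Chaidez and Torres de Lizaur \cite{CCT} studied this in the $C^1$-topology. Their main theorem concerns integral homology spheres: on each $C^1$-open set of non-vanishing fields of fixed helicity, either the Ruelle invariant or the topological entropy is continuous and non-constant. On other manifolds they used locally defined invariants to prove that coadjoint orbits are $C^1$-nowhere dense.

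Those arguments create closed orbits by $C^1$-small perturbations. In the smooth topology, closing lemmas and generic equidistribution are known for Reeb flows \cite{Ir1,Ir2} and for area-preserving surface maps \cite{AI,CGPZ,EH,Pr}. The closest result to ours is due to Cardona, Edtmair and Prasad \cite{CEP}, who approximate every geodesible volume-preserving field, and every rational stable hypersurface, by one with equidistributed closed orbits. All these results require a contact form, a cross-section or a stabilizing form. For general energy levels the problem was raised by Fish and Hofer \cite{FH}. Some cohomological hypothesis is necessary by Herman's example \cite{He}, and smooth volume-preserving flows on $S^3$ need not have any closed orbit \cite{Sei}.

\subsection{Main results}
We address the following question.

\begin{question}
Is there a single continuous invariant, on an arbitrary three-manifold, that is everywhere independent of helicity in the smooth topology?
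\end{question}

The answer is yes on every nonzero helicity level. The invariants are explicit, see Definition \ref{def:I}.

\begin{mainthm}\label{thm:main}
There are $C^1$-continuous invariants $\cI_1,\cI_2,\ldots:\XX(M)\to\R$ such that the following holds for every non-empty $C^\infty$-open set $\cU\subset\XX(h)$.
\begin{enumerate}
\item If $h\ne0$, then $\cI_1$ is non-constant on $\cU$.
\item If $h\neq0$ and $\cU$ contains a non-vanishing field, then for every $N$ the set $(\cI_1,\dots,\cI_N)(\cU)$ has non-empty interior in $\R^N$.
\item If $h=0$, then $\cI_1$ is non-constant on $\cU$ provided that $\cU$ is $C^1$-open, or contains a field with a zero or a closed orbit.
\end{enumerate}
\end{mainthm}

Since $C^k$-open sets are $C^\infty$-open, items (1) and (2) hold in every $C^k$-topology. Compared with the main theorem of \cite{CCT}, the manifold is arbitrary, zeroes are allowed, and one invariant serves for all open sets. For the question of Arnold and Khesin we obtain the following.

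\begin{mainthm}\label{thm:dense}
If $h\ne0$, every coadjoint orbit in $\XX(h)$ is nowhere dense in $\XX(h)$ in the $C^k$-topology, for each $k=0,1,\dots,\infty$. If $h=0$, the same holds for $k=0,1$.
\end{mainthm}

Most of the paper is devoted to the closing lemma behind these statements. Each closed orbit carries the measure $dt$ given by the time of the flow. We say that a field has \emph{equidistributed closed orbits} if $\mu$ is a weak limit of finite positive combinations of these measures. Its closed orbits are then dense in $M$.

\begin{mainthm}\label{thm:closing}
Let $h\neq0$. Among the non-vanishing fields in $\XX(h)$, with the $C^\infty$-topology, those with equidistributed closed orbits form a residual set.
\end{mainthm}

\begin{maincor}\label{cor:ham}
Let $(W,\Omega)$ be a symplectic four-manifold, and let $\{\mathsf H=0\}$ be a compact regular level of a smooth function, on which $\Omega$ is exact. There are functions $\mathsf H'$ arbitrarily $C^\infty$-close to $\mathsf H$ whose periodic orbits are dense in $\{\mathsf H'=0\}$. This applies to all compact regular levels in $\R^4$ and in cotangent bundles of surfaces.
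\end{maincor}

\begin{remark}
One case of the question stays open. We do not know whether $\XX(0)$ contains a non-empty $C^\infty$-open set of fields with neither zeroes nor closed orbits. Only such a set could prevent item (1) of Theorem \ref{thm:main}, and with it Theorem \ref{thm:dense}, from holding in full at $h=0$. We also make no claim about the Ruelle invariant itself in the smooth topology.
\end{remark}

The proof of Theorem \ref{thm:closing} starts from Taubes's proof of the Weinstein conjecture \cite{T1}. One perturbs the Seiberg--Witten equations by $rX$ and looks for min-max solutions whose energy stays bounded as $r\to\infty$. Taubes applied this scheme to exact fields in \cite{T3}. Without a contact form the action does not control the energy, and he obtained invariant measures in place of closed orbits.

We add two ideas. First, we move $X$ in a direction $t$ in which the derivative of the min-max value is comparable to the energy, in the spirit of Struwe's monotonicity argument \cite{St}. Taubes's estimates then become a transport inequality in $(r,t)$ whose speed is integrable in $r$. This carries a Weyl law from moderate $r$ to arbitrarily large $r$. Second, we add to the functional a bump function of finitely many averages of the curvature. The min-max value detects the bump, which forces some solution to have bounded energy and prescribed averages. Reading off a Weyl law from reducible solutions goes back to \cite{CGHR,Su,CGS,CGPZ}, and using a Weyl law to close orbits is Irie's idea \cite{Ir1}.

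\subsection*{Organization of the paper}
Section \ref{sec:back} sets up notation, and Section \ref{sec:pert} gives two elementary perturbations that preserve helicity. Section \ref{sec:SW} contains the estimates for the Seiberg--Witten equations. Theorem \ref{thm:closing} and Corollary \ref{cor:ham} are proved in Section \ref{sec:equi}, Theorem \ref{thm:main} in Section \ref{sec:inv}, and Theorem \ref{thm:dense} in Section \ref{sec:orbits}.

\section{Background}\label{sec:back}

We orient $M$ by $\mu$. For a one-form $\beta$, define the exact field $\curl\beta$ by $\iota_{\curl\beta}\mu=d\beta$, and set $\cs(\beta)=\int_M\beta\wedge d\beta$. By Stokes' theorem,
\begin{equation}\label{eq:hel}
\cH(X+\curl\beta)=\cH(X)+2\int_M\beta(X)\,\mu+\cs(\beta).
\end{equation}

A \emph{critical element} of $X$ is a zero or a closed orbit. Closed orbits are non-constant and traversed once. We write $T_\gamma$ for the period of a closed orbit $\gamma$ and $P_\gamma$ for its linearized return map. A zero $x$ is \emph{nondegenerate} if $\det DX(x)\ne0$, and a closed orbit is nondegenerate if $\det(1-P_\gamma)\neq0$. Nondegenerate critical elements have unique continuations to $C^1$-nearby fields. We also set
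\[
A(\gamma)=\sup\Big\{\Big|\int_\gamma\alpha\Big| : d\alpha=\iota_X\mu\Big\}\in[0,\infty].
\]
This is infinite exactly when $\gamma$ is nonzero in $H_1(M;\R)$. Otherwise the integral does not depend on $\alpha$.

The following form of the Pugh--Robinson closing lemma \cite{PR} is used only when $h=0$ or $k=0$.

\begin{thm}[{\cite[Section 3.3]{CCT}}]\label{thm:C1}
For every $h$, the fields with a closed orbit are $C^1$-dense in $\XX(h)$.
\end{thm}

\section{Perturbations with fixed helicity}\label{sec:pert}

Both constructions below are variants of those in \cite{CCT}.

\begin{lemma}\label{lem:nondeg}
Let $\gamma_1,\dots,\gamma_N$ be distinct critical elements of $X\in\XX(h)$, where $X\not\equiv0$. There are fields in $\XX(h)$, arbitrarily $C^\infty$-close to $X$ and equal to $X$ along the $\gamma_i$, for which every $\gamma_i$ is nondegenerate and every closed orbit among them has $A(\gamma_i)>0$.
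\end{lemma}

\begin{proof}
At a zero $x$, take volume-preserving coordinates and a linear field given by an invertible traceless matrix $\Lambda$. Cut off a primitive of this field and add $\epsilon$ times its curl to $X$. The polynomial $\det(DX(x)+\epsilon\Lambda)$ is nonzero for small $\epsilon\ne0$.

At a closed orbit $\gamma$, take a flow box with $X=\partial_z$ and $\mu=dx\wedge dy\wedge dz$ that meets $\gamma$ in the $z$-axis. Let $b\ge0$ be a bump function in the box, equal to a nonzero function of $z$ near the axis. Adding $\epsilon\curl(b\,(x^2+y^2)dz)$ composes $P_\gamma$ with a rotation by an angle $\vartheta$ proportional to $\epsilon$. The new trace has the form $c_1\cos\vartheta+c_2\sin\vartheta$, so it differs from $2$ for small $\vartheta\neq0$. If $A(\gamma)=0$, we also add $\epsilon\curl(b\,dz)$. This changes $A(\gamma)$ but not the field near $\gamma$.

Finally, fix beforehand a one-form $\beta$ supported away from the $\gamma_i$ with $\int\beta(X)\mu\neq0$. By \eqref{eq:hel}, adding a small multiple of $\curl\beta$ restores the helicity.
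\end{proof}

\begin{lemma}\label{lem:time}
Let $\gamma_1,\dots,\gamma_N$ be distinct critical elements of $X\in\XX(h)$. For $c\in\R^N$ near $(1,\dots,1)$ there are a positive function $f_c$, equal to $c_i$ near $\gamma_i$, and a diffeomorphism $\varphi_c$ such that $X_c=(\varphi_c)_*(f_cX)$ satisfies $\varphi_c^*(\iota_{X_c}\mu)=\iota_X\mu$. We have $X_c\in\XX(h)$, and $f_c\to1$ and $X_c\to X$ smoothly as $c\to(1,\dots,1)$.
\end{lemma}

\begin{proof}
Choose functions $g_i$ of zero mean, equal to $1$ near $\gamma_i$ and to $0$ near the other $\gamma_j$. Put $1/f_c=1+\sum_i(c_i^{-1}-1)g_i$. Moser's argument gives $\varphi_c$ with $\varphi_c^*\mu=\mu/f_c$, tending to the identity as $c\to(1,\dots,1)$. The identity for $\iota_{X_c}\mu$ follows, and it shows that $X_c$ is exact with helicity $h$.
\end{proof}

\section{Seiberg--Witten equations of an exact field}\label{sec:SW}

In this section we bound solutions in terms of their energy, and show that solutions of bounded energy produce closed orbits. The estimates are modelled on \cite{T1,T3}. We give proofs because we need one fixed metric for a whole family of fields, which therefore cannot have unit length.

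\subsection{The equations}
Fix a metric with volume form $\mu$, and use it to identify vector fields with one-forms. Fix a spin structure with spinor bundle $S$. Write Clifford multiplication by $v$ as $i\tau(v)$, where $\tau(e_1)\tau(e_2)=i\tau(e_3)$ in an oriented orthonormal frame. Thus the $\tau(e_j)$ are Pauli matrices. A real one-form $a$ defines a connection $\nabla=\nabla^{LC}-ia$ on $S$, with Dirac operator $D_a=D_0+\tau(a)$. We always write $B=\curl a$.

For a spinor $\psi$, define $q(\psi)$ by $q(\psi)\cdot v=\langle\tau(v)\psi,\psi\rangle$. Then $|q(\psi)|=|\psi|^2$ and $\tau(q(\psi))\psi=|\psi|^2\psi$. Given an exact field $V$ and $r\ge1$, we consider the equations
\begin{equation}\label{eq:SW}
B=rV-q(\psi),\qquad D_a\psi=0 .
\end{equation}
A solution is \emph{reducible} if $\psi\equiv0$. We define its \emph{energy} to be
\[
\cE=1+\frac1r\int_M\big(|\nabla\psi|^2+|B|^2\big).
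\]
The Weitzenb\"ock formula $D_a^2=\nabla^*\nabla+\frac14\mathrm{scal}-\tau(B)$ shows that solutions satisfy
\begin{equation}\label{eq:W}
\nabla^*\nabla\psi+\big(|\psi|^2+\tfrac14\mathrm{scal}\big)\psi-r\tau(V)\psi=0 .
\end{equation}

\subsection{A priori estimates}
Let $\cV$ be a $C^\infty$-compact set of non-vanishing exact fields. In this section, constants $C$ depend only on $\cV$ and the metric.

\begin{prop}\label{prop:est}
Every solution of \eqref{eq:SW} with $V\in\cV$ satisfies:
\begin{enumerate}
\item[(a)] $|\psi|^2+|B|\le Cr$ and $|\nabla B|\le Cr^{3/2}$;
\item[(b)] $\cE\le\int_MV\cdot B+C$;
\item[(c)] $|\int_M\beta\wedge da|\le C\cE\|\beta\|_{C^1}$ for every one-form $\beta$;
\item[(d)] $|\cs(a)|\le Cr^{2/3}\cE^{4/3}$.
\end{enumerate}
\end{prop}

\begin{proof}
\step{Step 1: Pointwise and energy bounds.} By \eqref{eq:W},
\begin{equation}\label{eq:max}
\tfrac12d^*d|\psi|^2\le|\psi|^2\big(r|V|+C-|\psi|^2\big).
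\end{equation}
At a maximum of $|\psi|^2/|V|$, the left side is at least $-C|\psi|^2$. Hence there is a constant $C_0$ such that
\[
|\psi|^2\le\varrho:=(r+C_0)|V|,
\]
and so $|B|\le Cr$. Rescale a ball of radius $r^{-1/2}$ to unit size. The rescaled curvature and the spinor $r^{-1/2}\psi$ are bounded, so in a local Coulomb gauge the connection form is bounded in $C^{0,1/2}$. Interior estimates for the Dirac equation give $|\nabla\psi|\le Cr$. Differentiating \eqref{eq:SW} completes (a).

Next, pair \eqref{eq:W} with $\psi$ and integrate. Since $|\psi|^4-rV\cdot q(\psi)=|B|^2-rV\cdot B$, we get
\[
\int\big(|\nabla\psi|^2+|B|^2\big)=r\int V\cdot B-\tfrac14\int\mathrm{scal}\,|\psi|^2,
\]
which gives (b).

\step{Step 2: The small component of the spinor.} Split $S=S_+\oplus S_-$, where $\tau(V)=\pm|V|$ on $S_\pm$, and write $\psi=\psi_++\psi_-$. We have $\nabla=\nabla'+\Pi$, where $\nabla'$ preserves the splitting and $\Pi$ is an off-diagonal tensor depending only on $V$. Then
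\[
\langle\nabla\psi,\nabla\psi_-\rangle=|\nabla'\psi_-|^2+\langle\Pi\psi_+,\nabla'\psi_-\rangle+\langle\nabla\psi,\Pi\psi_-\rangle .
\]
Pair \eqref{eq:W} with $\psi_-$ and integrate the middle term above by parts. This gives
\[
\int\big(|\nabla'\psi_-|^2+r|V||\psi_-|^2\big)\le C\int\big(|\nabla\psi|+|\psi|\big)|\psi_-|\le C(r\cE)^{1/2}\|\psi_-\|_{L^2},
\]
and therefore
\begin{equation}\label{eq:minus}
\|\nabla'\psi_-\|_{L^2}^2+r\|\psi_-\|_{L^2}^2\le C\cE .
\end{equation}

\step{Step 3: The Jacobian.} Put $u=\psi_+/\sqrt\varrho$, so that $|u|\le1$. The curvature of $\nabla'$ on $S_+$ is $-iF$ with $F=da+F_0$, where $F_0$ depends only on $V$. Take a local oriented orthonormal frame with $e_3=V/|V|$, and let $B_\perp$ be the part of $B$ orthogonal to $V$. The first equation in \eqref{eq:SW} gives
\begin{equation}\label{eq:B}
B\cdot e_3=\varrho\,(1-|u|^2)+|\psi_-|^2-C_0|V|,\qquad|B_\perp|=2|\psi_+||\psi_-| .
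\end{equation}
In particular $r(1-|u|^2)\le C(|B|+1)$. Also $|\nabla'u|\le C(r^{-1/2}|\nabla\psi|+1)$. Hence
\begin{equation}\label{eq:YMH}
\int\Big(|\nabla'u|^2+r^{-1}|F|^2+r(1-|u|^2)^2\Big)\le C\cE .
\end{equation}
Define $j=\operatorname{Im}(\bar u\,\nabla'u)$ and $J=dj+F$. Then
\begin{equation}\label{eq:J}
J(v,v')=2\operatorname{Im}\big(\overline{\nabla'_vu}\;\nabla'_{v'}u\big)+(1-|u|^2)F(v,v').
\end{equation}
By \eqref{eq:YMH} and Step 1,
\[
\|j\|_{L^2}\le C\cE^{1/2},\qquad\|J\|_{L^1}\le C\cE,\qquad\|J\|_{L^\infty}\le Cr .
\]
Since $da=J-dj-F_0$, an integration by parts yields
\begin{equation}\label{eq:aJ}
\Big|\int\beta\wedge da-\int\beta\wedge J\Big|\le C\cE^{1/2}\|\beta\|_{C^1}.
\end{equation}
This proves (c).

\step{Step 4: The Chern--Simons bound.} Replacing $a$ by its coexact part shows that $|\cs(a)|\le C\|da\|^2_{H^{-1/2}}$. The embedding $L^{3/2}\subset H^{-1/2}$ gives
\[
\|J\|_{H^{-1/2}}^2\le C\|J\|_{L^1}^{4/3}\|J\|_{L^\infty}^{2/3}\le Cr^{2/3}\cE^{4/3}.
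\]
Moreover $\|dj\|_{L^2}\le\|J\|_{L^2}+\|F\|_{L^2}\le C(r\cE)^{1/2}$. By interpolation,
\[
\|dj\|^2_{H^{-1/2}}\le C\|j\|_{L^2}\|dj\|_{L^2}\le Cr^{1/2}\cE .
\]
As $r,\cE\ge1$, item (d) follows.
\end{proof}

\subsection{Solutions of bounded energy}
We use the following compactness theorem of Parise, Pigati and Stern.

\begin{thm}[{\cite[Theorem 1.2(i)]{PPS}}]\label{thm:PPS}
Let $u_n$ be smooth sections, with $|u_n|\le1$, of a Hermitian line bundle over $M$ equipped with unitary connections $\nabla'_n$. Suppose that $r_n\to\infty$ and that the left side of \eqref{eq:YMH} is bounded. Then, along a subsequence, the forms $J_n$ converge as currents to $2\pi\Gamma$, where $\Gamma$ is an integral $1$-cycle.
\end{thm}

\begin{prop}\label{prop:limit}
Let $(a_n,\psi_n)$ solve \eqref{eq:SW} with $r_n\to\infty$, with $V_n\to V$ in $\cV$, and with energy at most $E$. There is a finite, possibly empty, sum $\Gamma$ of closed orbits of $V$ with positive integer multiplicities such that, along a subsequence and for every one-form $\beta$,
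\[
\limsup_n\Big|\int_M\beta\wedge da_n-2\pi\int_\Gamma\beta\Big|\le CE^{1/2}\|\beta\|_{C^1}.
\]
\end{prop}

\begin{proof}
For large $n$ the Hermitian line bundles $S_+$ of the fields $V_n$ are isomorphic. Theorem \ref{thm:PPS} gives an integral cycle $\Gamma$, and \eqref{eq:aJ} gives the stated inequality. It remains to identify $\Gamma$.

We drop the index $n$. On $S_+$ we have $\tau(e_3)=1$ and $\tau(e_2)=i\tau(e_1)$, and $\tau(e_1)$ maps $S_+$ to $S_-$. The two components of the equation $D_a\psi_+=-D_a\psi_-$ therefore give
\[
|\nabla'_3u|+|\nabla'_1u+i\nabla'_2u|\le C(1+\zeta),\qquad\zeta=r^{-1/2}|\nabla'\psi_-| .
\]
By \eqref{eq:minus}, $\zeta\to0$ in $L^2$. Note that
\[
2\operatorname{Im}\big(\overline{\nabla'_1u}\,\nabla'_2u\big)=|\nabla'_1u|^2+|\nabla'_2u|^2-|\nabla'_1u+i\nabla'_2u|^2,
\]
and that $F(e_1,e_2)\ge-C$ by \eqref{eq:B}. So \eqref{eq:J} implies
\begin{gather*}
J(e_1,e_2)\ge-C(1+\zeta^2),\\
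|J(e_1,e_3)|+|J(e_2,e_3)|\le C\big((1+\zeta)|\nabla'u|+|B_\perp|+1\big).
\end{gather*}
Both $\nabla'u$ and $B_\perp$ are bounded in $L^2$, by \eqref{eq:YMH}, \eqref{eq:B} and \eqref{eq:minus}. Thus the vector field dual to $J$ is the sum of a non-negative multiple of $V_n$, a term bounded in $L^2$, and a term tending to zero in $L^1$.

In the limit, the vector measure $\Gamma$ equals $V\nu$ plus an $L^2$ field, for some measure $\nu\ge0$. Since $\Gamma$ is concentrated on a set of zero volume, its oriented tangent is $V/|V|$ almost everywhere. An integral $1$-cycle is a countable sum of closed Lipschitz curves whose lengths add up to its mass \cite[4.2.25]{Fe}. Each curve is then positively tangent to $V$, so it covers a closed orbit. There are finitely many curves, because closed orbits of $V$ have length bounded below.
\end{proof}

\section{Equidistribution of closed orbits}\label{sec:equi}

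The goal of this section is the following perturbation result, from which Theorem \ref{thm:closing} follows by a Baire argument.

\begin{prop}\label{prop:key}
Let $X$ be a non-vanishing exact field of helicity $h>0$. Fix one-forms $\beta_2,\dots,\beta_m$ and $\eta>0$. Every $C^\infty$-neighborhood of $X$ in $\XX(M)$ contains a field $V$ with finitely many closed orbits $\gamma_l$ and weights $c_l>0$ such that
\[
\Big|\sum_lc_l\int_{\gamma_l}\beta_i-\int_M\beta_i(X)\,\mu\Big|\le2\sqrt h\,\eta\qquad\text{for }i=2,\dots,m.
\]
\end{prop}

Let $\beta_0=\alpha$ be a primitive of $\iota_X\mu$, and let $\beta_1$ be the metric dual of $X$. Define
\[
p(a)=(p_0,\dots,p_m),\qquad p_i=\int_M\beta_i\wedge da .
\]
In particular $p_i(\alpha)=\int\beta_i(X)\mu$ and $p_1(a)=\int X\cdot B$.

\subsection{Min-max values}
We recall what we need from the monopole Floer homology of Kronheimer and Mrowka \cite{KM}. Up to a constant rescaling of the spinor, their Chern--Simons--Dirac functional for our spin structure is
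\[
\cL(a,\psi)=\tfrac12\cs(a)+\int_M\langle D_a\psi,\psi\rangle .
\]
It is gauge invariant. If $g$ is a smooth compactly supported function on $\R^{m+1}$, then $g\circ p$ is a cylinder function in the sense of \cite[Section 11.1]{KM}. Any finite set of cylinder functions lies in a large Banach space $\cP$ of tame perturbations \cite[Section 11.6]{KM}. We regard the elements of $\cP$ as functions, and enlarge the weights defining the norm so that $\sup|f|\le\|f\|_\cP$.

\begin{enumerate}
\item[(F1)] For $f$ in a dense subset of $\cP$, called \emph{admissible}, the functional $\cL+f$ has finitely many critical points modulo gauge and defines a $\mathbb Z$-graded complex $\widehat C(f)$ with homology $\widehat{HM}$. The generators are the irreducible critical points, and the pairs formed by a reducible critical point and a negative eigenvalue of the perturbed Dirac operator there. The degree of an irreducible generator is minus the spectral flow from a fixed reference operator to its extended Hessian. The degree of a reducible generator is at most the corresponding number plus a fixed constant. See \cite[Sections 12--15 and 22]{KM} and the summary in \cite[Section 2.2]{CGHR}.

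\item[(F2)] The degrees $\kappa$ with $\widehat{HM}_\kappa\ne0$ are unbounded below \cite[Section 35.1]{KM}. In sufficiently negative degrees the ``to'' version of the homology vanishes, so the map $\widehat{HM}\to\overline{HM}$ of the exact sequence is injective there. On irreducible generators, the underlying chain map counts downward gradient trajectories of $\cL+f$ that end at reducibles \cite[Section 22]{KM}.

\item[(F3)] For admissible $f$ and $f'$ there is a degree-preserving quasi-isomorphism $\widehat C(f)\to\widehat C(f')$. It counts possibly broken downward gradient trajectories of $\cL+f_\sigma$, $\sigma\in\R$. Here $f_\sigma$ runs monotonically along the segment from $f$ to $f'$, plus an arbitrarily small generic term compactly supported in $\sigma$. This is the usual continuation map, that is, the construction of \cite[Sections 24--25]{KM} for a product cobordism with the perturbation interpolated directly between the two ends. Compare \cite{T1,CGPZ}.

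\item[(F4)] If $f_n\to f$ in $\cP$, any sequence of critical points of $\cL+f_n$ has a subsequence converging smoothly, modulo gauge, to a critical point of $\cL+f$. See \cite[Propositions 10.7.2 and 11.6.4]{KM}.
\end{enumerate}

We also use two estimates of Taubes \cite[Theorem 2 and Proposition 2.2]{T2}.

\begin{enumerate}
\item[(F5)] There is $\delta\in(0,\frac12]$ with the following property. If $|B|=O(r)$ and $|\nabla B|=O(r^{3/2})$, then the complex spectral flow from $D_0$ to $D_a$ equals $\cs(a)/8\pi^2+O(r^{2-\delta})$, and $D_a$ has $O(r^{3/2})$ eigenvalues of size $O(r^{1/2})$.
\end{enumerate}

Fix a very negative $\kappa$ with $\widehat{HM}_\kappa\ne0$, and put $R=2\pi\sqrt{-\kappa}$. By (F2), $R$ can be taken arbitrarily large. For admissible $f$, define the \emph{level} of a chain to be the largest value of $\cL+f$ on its generators. Let $\ell(f)$ be the least level of a cycle of degree $\kappa$ that is not a boundary.

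Along a trajectory in (F3) we have $\frac d{d\sigma}(\cL+f_\sigma)\le\partial_\sigma f_\sigma$. So the continuation map raises levels by at most $\sup|f-f'|$ plus an arbitrarily small amount. Hence
\begin{equation}\label{eq:lip}
|\ell(f)-\ell(f')|\le\sup|f-f'|,
\end{equation}
and $\ell$ extends continuously to $\cP$. By (F2), a nontrivial cycle of degree $\kappa$ either contains a reducible generator or contains a generator that flows down to a reducible. With (F4), this gives for all $f\in\cP$
\begin{equation}\label{eq:tower}
\ell(f)\ge\min\{(\cL+f)(a,0):(a,0)\text{ is a critical point of }\cL+f\}.
\end{equation}

\subsection{A three-parameter family}
Put $y^*=h^{-1/2}p(\alpha)\in\R^{m+1}$. Define
\[
\chi(y)=\exp\Big(\frac{-1}{\eta^2-|y-y^*|^2}\Big)\quad\text{if }|y-y^*|<\eta,
\]
and $\chi(y)=0$ otherwise. Let $\chi_0>0$ be the minimum of $\chi$ on the ball $|y-y^*|\le\eta/2$. For parameters
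\[
x=(r,s,t)\in Q=[1,\bar r]\times[0,\epsilon]\times[-\epsilon,\epsilon],
\]
we set
\[
G_x(y)=r\big(y_0+ty_1+sR\,\chi(y/R)\big),\qquad\cL_x=\cL-G_x\circ p .
\]
A critical point $(a,\psi)$ of $\cL_x$ solves \eqref{eq:SW} for the field
\begin{equation}\label{eq:V}
V=\curl\alpha',\qquad\alpha'=\alpha+t\beta_1+s\sum_i\partial_i\chi\big(p(a)/R\big)\beta_i .
\end{equation}
The coefficients of $\alpha'-\alpha$ are $O(\epsilon)$, uniformly in $R$ and $\bar r$. So for small $\epsilon$ all these fields lie in a fixed compact set $\cV$ of non-vanishing fields of positive helicity, contained in the given neighborhood of $X$. From now on, \emph{constants are independent of $R$ and $\bar r$} unless stated otherwise.

By Proposition \ref{prop:est}(b,c), we have $\cE\le p_1+C\epsilon\cE+C$. We fix $\epsilon$ so small that, for some constant $C_1$, every critical point satisfies
\begin{equation}\label{eq:Ep}
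\cE\le2(p_1+C_1).
\end{equation}

To apply the previous subsection, we cut off $G_x$. Let $\theta$ be a compactly supported function equal to $1$ on the unit ball, and put $\theta_L(y)=\theta(y/L)$. For fixed $R$ and $\bar r$, the gradient of $\theta_LG_x$ is bounded independently of $L\ge1$ and $x\in Q$. The maximum principle applied to \eqref{eq:max} then bounds $\psi$, $B$ and $p(a)$ at all critical points of $\cL-(\theta_LG_x)\circ p$, independently of $L$. So for large $L$ this functional has the same critical points as $\cL_x$, and agrees with $\cL_x$ near them.

The perturbations $f_x=-(\theta_LG_x)\circ p$ lie in the span of three cylinder functions, which we include in $\cP$. We define
\[
w(x)=-\ell(f_x)/r .
\]
By \eqref{eq:lip}, $w$ is Lipschitz on $Q$, with a constant that may depend on $R$ and $\bar r$.

\begin{lemma}\label{lem:selected}
For every $x\in Q$ there is a critical point $(a,\psi)$ of $\cL_x$ with $\cL_x(a,\psi)=-rw(x)$ such that
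\[
\cs(a)\le R^2+Cr^{2-\delta},\qquad\text{and}\qquad\cs(a)\ge R^2-Cr^{2-\delta}\ \text{ if }\psi\not\equiv0 .
\]
\end{lemma}

We call such critical points \emph{selected}.

\begin{proof}
Take admissible $f_n\to f_x$, and generators of degree $\kappa$ at level $\ell(f_n)$. By (F4) we may assume that they converge to a critical point $(a,\psi)$ of $\cL_x$ with value $\ell(f_x)$. If $\psi\not\equiv0$, they are irreducible for large $n$.

The extended Hessian at $(a,\psi)$ is a sum of three terms. The first is $T\oplus D_a$, where $T$ is a fixed Dirac-type operator on forms. The second is a bundle endomorphism of size $O(|\psi|)=O(r^{1/2})$. The third comes from $G_x\circ p$ and has rank at most $m+1$. Proposition \ref{prop:est}(a) allows us to use (F5), so $T\oplus D_a$ has $O(r^{3/2})$ eigenvalues of size $O(r^{1/2})$.

The Hessians of the generators converge to this operator. Hence, for large $n$, the real spectral flow in (F1) differs by $O(r^{3/2})$ from twice the complex spectral flow from $D_0$ to $D_a$. By (F1) and (F5),
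\[
\kappa\le-\cs(a)/4\pi^2+O(r^{2-\delta}),
\]
with equality up to the error term if $\psi\not\equiv0$. Since $R^2=-4\pi^2\kappa$, this is the claim.
\end{proof}

\begin{lemma}\label{lem:der}
Let $x(\lambda)=(r,s,t)$ be a real analytic path in $Q$. For almost every $\lambda$, every selected critical point at $x(\lambda)$ satisfies
\[
\frac{d}{d\lambda}w(x(\lambda))=\frac{\cs(a)}{2r^2}\,\dot r+R\,\chi\big(p(a)/R\big)\,\dot s+p_1(a)\,\dot t .
\]
\end{lemma}

\begin{proof}
Consider the triples $(\lambda,a,\psi)$, with $(a,\psi)$ of Sobolev class $H^2$ and $d^*a=0$, such that $(a,\psi)$ is critical for $\cL_{x(\lambda)}$. Where $\chi(p(a)/R)>0$, the defining equations are real analytic. The remaining triples are also critical for the analytic family obtained by replacing $\chi$ with $0$, and have the same value and $\lambda$-derivative in that family. It therefore suffices to treat an analytic family.

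By ellipticity, the linearized equations have finite-dimensional kernel and closed range. Lyapunov--Schmidt reduction shows that the solution set is locally a finite-dimensional real analytic set. It is thus a countable union of smooth submanifolds $Z$, see \cite{BM}. On each $Z$, the differential of the functional is $(\partial_\lambda\cL_{x(\lambda)})\,d\lambda$. By Sard's theorem, almost every $\lambda$ is a regular value of all the projections $Z\to\R$.

Near a regular point of $Z$, the functional is a smooth function $\ell_n(\lambda)$ with $\ell_n'=\partial_\lambda\cL_{x(\lambda)}$, and countably many such functions suffice. The Lipschitz function $-rw$ has the same derivative as $\ell_n$ at almost every point where the two agree. Consequently, for almost every $\lambda$, every selected critical point satisfies
\[
\frac d{d\lambda}(rw)=\frac{G_x(p)}{r}\,\dot r+rR\,\chi(p/R)\,\dot s+rp_1\,\dot t .
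\]
Since $D_a\psi=0$, we also have $rw=G_x(p)-\frac12\cs(a)$. The formula follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}
Put $r_1=R^{2/(2-\delta)}$, so that $r_1^{2-\delta}=R^2$ and $r_1^{1-\delta}=o(R)$. Let $\bar r\ge r_1$ be arbitrary. All $o(R)$ terms below are uniform in $\bar r$. We write
\[
h_t=\cs(\alpha+t\beta_1)=h+O(t),\qquad v=w+\frac{R^2}{2r}.
\]
Then $v=w+o(R)$ at $r=r_1$. For fixed $s$ and $t$, Lemma \ref{lem:der} gives, for almost every $r$,
\begin{equation}\label{eq:v}
\partial_rv=\frac{\cs(a)-R^2}{2r^2}.
\end{equation}
By Lemma \ref{lem:selected}, this is at most $Cr^{-\delta}$. It is at least $-Cr^{-\delta}$ when the selected point is irreducible.

At a reducible critical point we have $da=r\,d\alpha'$, with $\alpha'$ as in \eqref{eq:V}. Writing $\alpha'=\alpha+t\beta_1+\xi$, we compute
\begin{equation}\label{eq:red}
-\frac{\cL_x(a,0)}r=\frac r2\big(h_t-\cs(\xi)\big)+sR\,\chi\Big(\frac rR\,p(\alpha')\Big),\qquad|\cs(\xi)|\le Cs^2 .
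\end{equation}

\step{Step 1: Upper bound without the bump.} Let $s=0$. By \eqref{eq:tower} and \eqref{eq:red}, $w\le rh_t/2$. At $r=R/\sqrt{h_t}$, which lies in $[1,r_1]$ for large $R$, this says that $v\le R\sqrt{h_t}$. Integrating \eqref{eq:v} up to $r_1$ gives
\begin{equation}\label{eq:upper}
w(r_1,0,t)\le R\sqrt{h_t}+o(R).
\end{equation}

\step{Step 2: Lower bound with the bump.} We claim that there is $s_0\in(0,\epsilon]$, independent of $R$ and $\bar r$, such that
\begin{equation}\label{eq:lower}
w(r_1,s_0,t)\ge R\big(\sqrt h+\tfrac12s_0\chi_0\big)-o(R)\qquad\text{for }|t|\le s_0^2 .
\end{equation}
Let $s$ be small and $|t|\le s^2$. Suppose that some selected point at $(r,s,t)$ is reducible, and put $z=r/R$. By \eqref{eq:red}, with $h'=h-Cs^2$ for a suitable constant $C$,
\[
\frac vR\ge\frac{zh'}2+\frac1{2z}+s\chi\big(zp(\alpha')\big)=\sqrt{h'}+\frac{(z\sqrt{h'}-1)^2}{2z}+s\chi\big(zp(\alpha')\big).
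\]
There is $\eta'>0$ such that, for small $s$, the condition $|z\sqrt h-1|\le\eta'$ implies $|zp(\alpha')-y^*|\le\eta/2$. In that case the last term is at least $s\chi_0$. If $|z\sqrt h-1|>\eta'$, then for small $s$ the middle term exceeds a positive constant depending only on $\eta'$ and $h$, and so it exceeds $s\chi_0$. Since $\sqrt{h'}=\sqrt h-O(s^2)$, we can fix a small $s=s_0$ for which, in both cases,
\begin{equation}\label{eq:vred}
v\ge R\big(\sqrt h+\tfrac12s_0\chi_0\big).
\end{equation}

At $r=1$ we have $|\cs(a)|\le C$, so for large $R$ the selected points there are reducible. Let $r_0$ be the supremum of the $r\in[1,r_1]$ at which some selected point is reducible. By continuity, \eqref{eq:vred} holds at $r_0$. Almost everywhere on $(r_0,r_1]$ we have $\partial_rv\ge-Cr^{-\delta}$. Integrating proves \eqref{eq:lower}.

\step{Step 3: Transport to large $r$.} For $r\ge r_1$, every selected point satisfies $|\cs(a)|\le Cr^{2-\delta}$. This follows from Lemma \ref{lem:selected}, since $R^2\le r^{2-\delta}$ and a reducible has $\cs(a)=r^2\cH(V)>0$. Combining this bound with Proposition \ref{prop:est}(d) gives
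\[
|\cs(a)|\le\big(Cr^{2-\delta}\big)^{1/4}\big(Cr^{2/3}\cE^{4/3}\big)^{3/4}=Cr^{1-\delta/4}\cE .
\]
By \eqref{eq:Ep}, there is a constant $C_2$ such that
\begin{equation}\label{eq:transport}
\frac{|\cs(a)|}{2r^2}\le C_2\,r^{-1-\delta/4}(p_1+C_1).
\end{equation}
Define
\[
\Theta(r)=\frac{4C_2}\delta\big(r^{-\delta/4}-\bar r^{-\delta/4}\big),\qquad t_1=\Theta(r_1).
\]
Then $\Theta(\bar r)=0$, and $t_1\to0$ as $R\to\infty$, uniformly in $\bar r$. Fix $s$ and follow the path $t=\pm\Theta(r)$ for $r\in[r_1,\bar r]$. Lemma \ref{lem:der} gives
\[
\frac d{dr}(w+C_1t)=\frac{\cs(a)}{2r^2}\mp C_2\,r^{-1-\delta/4}(p_1+C_1).
\]
By \eqref{eq:transport}, $w+C_1t$ is non-increasing along $t=\Theta(r)$ and non-decreasing along $t=-\Theta(r)$. With \eqref{eq:upper} and \eqref{eq:lower}, we obtain
\begin{align*}
w(\bar r,0,0)&\le w(r_1,0,t_1)+C_1t_1\le R\sqrt h+o(R),\\
w(\bar r,s_0,0)&\ge w(r_1,s_0,-t_1)-C_1t_1\ge R\big(\sqrt h+\tfrac12s_0\chi_0\big)-o(R).
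\end{align*}

\step{Step 4: Conclusion.} Fix $R$ large. By Step 3, $w(\bar r,s_0,0)>w(\bar r,0,0)$ for \emph{every} $\bar r\ge r_1$. Apply Lemma \ref{lem:der} to the path $s\mapsto(\bar r,s,0)$. It shows that for some $s$ there is a critical point with $\chi(p(a)/R)>0$, that is,
\[
|p(a)/R-y^*|<\eta .
\]
This critical point solves \eqref{eq:SW} with $r=\bar r$ for some field in $\cV$. By \eqref{eq:Ep}, its energy is at most $CR$.

Now let $\bar r\to\infty$ with $R$ fixed. Proposition \ref{prop:limit} gives $V\in\cV$ and a positive sum $\Gamma$ of closed orbits of $V$ such that
\[
\Big|\frac{2\pi}R\int_\Gamma\beta_i-\frac1{\sqrt h}\int_M\beta_i(X)\,\mu\Big|\le\eta+CR^{-1/2}\qquad\text{for all }i .
\]
If $R$ was chosen large enough, the right side is at most $2\eta$. Multiplying by $\sqrt h$ finishes the proof. \qed

\subsection{Proof of Theorem \ref{thm:closing} and Corollary \ref{cor:ham}}

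\begin{proof}[Proof of Theorem \ref{thm:closing}]
Replacing $\mu$ by $-\mu$ reverses the sign of the helicity, so we may assume $h>0$. The non-vanishing fields in $\XX(h)$ form a Baire space, being an open subset of a closed subset of a Fr\'echet space.

Choose a $C^0$-dense sequence of smooth one-forms $\beta_2,\beta_3,\dots$. Let $\mathcal G_m$ be the set of non-vanishing $Y\in\XX(h)$ that have finitely many nondegenerate closed orbits $\gamma_l$ and weights $c_l>0$ with
\[
\Big|\sum_lc_l\int_{\gamma_l}\beta_i-\int_M\beta_i(Y)\,\mu\Big|<\frac1m\qquad\text{for }i=2,\dots,m.
\]
This set is open. It is also dense. Indeed, take $V$ from Proposition \ref{prop:key}, multiply it by $(h/\cH(V))^{1/2}$, and apply Lemma \ref{lem:nondeg}. Neither operation changes the curves $\gamma_l$.

For $Y\in\bigcap_m\mathcal G_m$ we obtain positive combinations $\nu_m$ of orbit measures with $\int\beta_i(Y)\,d\nu_m\to\int\beta_i(Y)\,\mu$ for each $i$. The functions $\beta_i(Y)$ are dense in $C^0(M)$, because $Y$ does not vanish. One of them exceeds $1$ everywhere, so the masses of the $\nu_m$ are bounded. Hence $\nu_m\to\mu$ weakly.
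\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ham}]
We may treat each component $M$ of the level separately. Choose a volume form $\mu$ and write $\Omega|_M=\iota_X\mu$. Then $X$ is exact and non-vanishing. By \eqref{eq:hel}, an arbitrarily small exact perturbation makes its helicity nonzero. Theorem \ref{thm:closing} and Hodge theory then give a $C^\infty$-small one-form $\beta$ such that the closed leaves of $\ker(\Omega|_M+d\beta)$ are dense.

Extend $\beta$ to a small one-form with compact support near $M$. Moser's argument gives a diffeomorphism $\varphi$ of $W$, close to the identity, with $\varphi^*\Omega=\Omega+d\beta$. Take $\mathsf H'=\mathsf H\circ\varphi^{-1}$.
\end{proof}

\section{Global invariants from critical elements}\label{sec:inv}

Invariants attached to zeroes and closed orbits were suggested in \cite[Section I.9]{AK}, and used near suitable coadjoint orbits in \cite{CCT}. To make them global, we weight each critical element so that it fades out as it degenerates.

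\subsection{Definition and continuity}

\begin{definition}\label{def:I}
The \emph{weights} of a zero $x$ and of a closed orbit $\gamma$ of $X$ are
\[
|\det DX(x)|^{1/3}\qquad\text{and}\qquad\frac{\min\{1,|\det(1-P_\gamma)|\}}{T_\gamma}.
\]
We let $\cI_n(X)$ be the $n$-th largest weight of a critical element of $X$, counted with repetition. If fewer than $n$ critical elements have positive weight, we set $\cI_n(X)=0$.
\end{definition}

Weights are unchanged under pushforward by any diffeomorphism. The next lemma shows that the definition makes sense.

\begin{lemma}\label{lem:cont}
For each $\epsilon>0$, a field $X$ has finitely many critical elements of weight at least $\epsilon$. Each $\cI_n$ is $C^1$-continuous.
\end{lemma}

\begin{proof}
Let $X_l\to X$ in $C^1$, and let $\gamma_l$ be a critical element of $X_l$ of weight at least $\epsilon$. We claim that, along a subsequence, $\gamma_l$ is the continuation of a nondegenerate critical element of $X$. This is clear for zeroes. So let the $\gamma_l$ be closed orbits. Their periods $T_l$ are at most $1/\epsilon$, and we may assume that $T_l\to T$ and $\gamma_l(0)\to x$.

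\step{Step 1: The orbits do not collapse.} Suppose that $T=0$ or $X(x)=0$. Then the orbits shrink to $x$, and we work in a chart. We may assume that the unit vectors $v_l=\dot\gamma_l(0)/|\dot\gamma_l(0)|$ converge to some $v$. If $\phi_l^t$ is the flow of $X_l$, then $D\phi_l^t\,v_l=\dot\gamma_l(t)/|\dot\gamma_l(0)|$ has zero mean over $[0,T_l]$. When $T=0$ this forces $v=0$, which is absurd.

When $T>0$, put $\Lambda=DX(x)$. In the limit,
\[
e^{T\Lambda}v=v,\qquad\int_0^Te^{t\Lambda}v\,dt=0 .
\]
Since $|\det(1-P_{\gamma_l})|\ge\epsilon T_l$, the eigenvalue $1$ of $e^{T\Lambda}$ is simple. So $v$ is an eigenvector of $\Lambda$ with a real eigenvalue, which must be $0$. The integral then equals $Tv\ne0$, a contradiction.

\step{Step 2: The limit is simple.} The $\gamma_l$ therefore converge to an $m$-fold cover of a closed orbit $\gamma$ with $\det(1-P_\gamma^m)\neq0$. In particular $\gamma$ is nondegenerate. For large $l$, the $m$-th iterate of the return map of $X_l$ has exactly one fixed point near $\gamma$, and it lies on the continuation of $\gamma$. Hence $\gamma_l$ is that continuation, and $m=1$. This proves the claim.

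Taking $X_l=X$ gives the finiteness. Weights vary continuously along continuations. So for $Y$ near $X$, the claim shows that every critical element of $Y$ of weight at least $\epsilon$ continues one of $X$ of weight at least $\epsilon$. Conversely, all the latter persist, with nearby weights. As $\epsilon$ is arbitrary, $\cI_n$ is continuous.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\step{Step 1: Positive weights move independently.} Suppose that $X\in\cU$ has $\cI_N(X)>0$. Let $\gamma_1,\dots,\gamma_{N'}$ be all the critical elements of weight at least $\cI_N(X)$, with weights $W_1\ge\dots\ge W_{N'}$. Here $N'\ge N$. By Lemma \ref{lem:cont}, the remaining weights are bounded by a number smaller than $\cI_N(X)$.

Consider the fields $X_c$ of Lemma \ref{lem:time}, which lie in $\cU$ for $c$ near $(1,\dots,1)$. The time change preserves the return maps. It multiplies $W_i$ by $c_i$, and multiplies every other weight by a factor between $\min f_c$ and $\max f_c$. So $(\cI_1,\dots,\cI_{N'})(X_c)$ is the decreasing rearrangement of $(c_iW_i)$. Every decreasing tuple near $(W_i)$ arises in this way. Thus $(\cI_1,\dots,\cI_N)(\cU)$ has non-empty interior.

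\step{Step 2: Finding positive weights.} By Step 1 and Lemma \ref{lem:nondeg}, it suffices to find a field in $\cU$, not identically zero, with one critical element for items (1) and (3), and with $N$ critical elements for item (2).

Suppose that $h\ne0$ and that $\cU$ contains a non-vanishing field. By Theorem \ref{thm:closing}, $\cU$ contains a field with dense closed orbits, hence with infinitely many. This proves (2). It also proves (1), since otherwise the fields in $\cU$ have zeroes.

For (3), Theorem \ref{thm:C1} shows that a $C^1$-open set contains a field with a closed orbit. So in both cases $\cU$ contains a field with a critical element. If this is the zero field, replace it by a small field $\curl(b\,dz)$ supported in a chart, which has zeroes and zero helicity. \qed

\section{Nowhere density of coadjoint orbits}\label{sec:orbits}

We now prove Theorem \ref{thm:dense}. Suppose that $\mathcal O(X)$ is $C^k$-dense in a non-empty $C^k$-open set $\cU\subset\XX(h)$. If $k\ge1$, the continuous invariant $\cI_1$ is constant on $\cU$, which contradicts Theorem \ref{thm:main} in the stated range of $h$ and $k$.

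It remains to treat $k=0$, for any $h$. We may assume that $X\in\cU$. Consider the invariant
\[
\cJ(Y)=\sup_\gamma\frac{\min\{1,A(\gamma)\}}{T_\gamma},
\]
where $\gamma$ ranges over the closed orbits of $Y$ and $\sup\emptyset=0$. We find a non-empty $C^0$-open subset of $\cU$ on which $\cJ>\cJ(X)$. Such a set misses $\mathcal O(X)$, which is the desired contradiction.

\step{Step 1: Increasing $\cJ$.} We claim that some $Y\in\cU$ has a nondegenerate closed orbit $\gamma$ with $\min\{1,A(\gamma)\}/T_\gamma>\cJ(X)$. If $\cJ(X)=0$, this follows from Theorem \ref{thm:C1} and Lemma \ref{lem:nondeg}.

If $\cJ(X)>0$, the supremum is attained. Indeed, along a maximizing sequence the periods are bounded above, and they are bounded below by the argument for $T=0$ in Lemma \ref{lem:cont}. So a subsequence converges smoothly to a periodic trajectory. The limit is non-constant, since otherwise $A$ would tend to zero. It is therefore an $m$-fold cover of a closed orbit $\gamma$, and
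\[
\cJ(X)=\frac{\min\{1,mA(\gamma)\}}{mT_\gamma}\le\frac{\min\{1,A(\gamma)\}}{T_\gamma}.
\]
Lemma \ref{lem:time} shortens the period of $\gamma$ without changing $A(\gamma)$. Lemma \ref{lem:nondeg} then makes the orbit nondegenerate, and the claim follows.

\step{Step 2: Persistence in $C^0$.} Let $Y'\in\XX(h)$ be $C^0$-close to $Y$. By Gronwall's inequality, the return map of $Y'$ to a small disk transverse to $\gamma$ is $C^0$-close to that of $Y$. The fixed point given by $\gamma$ has index $\pm1$. So $Y'$ has a closed orbit $\gamma'$ that is $C^1$-close to $\gamma$ and has nearly the same period.

The orbits $\gamma$ and $\gamma'$ are homologous. The coexact primitives of $\iota_Y\mu$ and $\iota_{Y'}\mu$ are $C^0$-close, by elliptic $L^4$ estimates and the Sobolev embedding. Hence $\min\{1,A(\gamma')\}$ is close to $\min\{1,A(\gamma)\}$. It follows that $\cJ(Y')>\cJ(X)$ for all $Y'$ in a $C^0$-neighborhood of $Y$. \qed

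\end{document}
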